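\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmM}{Main Theorem}
\newtheorem*{thmB}{Blokh Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\sm}{\setminus}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}

\begin{document}


\title[Periods of mildly dissipative diffeomorphisms]{Sets of periods
of mildly dissipative disk diffeomorphisms}
\author{Claude}
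\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a set of positive integers \emph{standard} if it is a finite union
of single numbers, progressions $\{k,2k,3k,\dots\}$ and cascades
$\{l,2l,4l,\dots\}$. An area-contracting embedding of the disk is
\emph{mildly dissipative} if the stable manifolds of its ergodic measures
cut the disk. We prove a Sharkovsky-type theorem for these maps, with no
assumption on the entropy: the set of periods is standard, up to finitely
many numbers. Conversely, every standard set containing $1$ occurs. Thus,
up to finite sets, mildly dissipative diffeomorphisms have the same sets
of periods as graph maps. The result applies to every real H\'enon map
whose Jacobian has modulus less than $1/4$. The case of zero entropy is
due to Crovisier, Pujals and Tresser.
\end{abstract}

\maketitle

\section{Introduction and statement of the results}\label{s:intro}

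A central problem of combinatorial dynamics is to decide which
\emph{cycles} (periodic orbits) can coexist for one map from a given
class. For continuous interval maps it has been solved with increasing
precision. The Sharkovsky Theorem \cite{sha} lists all possible sets of
periods. Blokh and Misiurewicz \cite{bm} attached to a cycle its
\emph{renormalization tower}, formed by the ratios of the periods of its
successive block structures, and showed that forcing orders towers
linearly. In their order the first entry different from $2$ is decisive.
If it is preceded by $j$ twos, then the cycle forces all large multiples
of $2^j$.

These results rest on the order of the real line, and one would like to
know how much of them survives without it. The ordering of periods is
lost already on the triod. What survives on all graphs is the shape of
the set of periods. Denote by $\Per(f)$ the set of least periods of the
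cycles of $f$.

\begin{definition}[Standard sets]
A \emph{progression} is a set $k\N=\{k,2k,3k,\dots\}$, and a
\emph{cascade} is a set $\{l,2l,4l,8l,\dots\}$. A \emph{standard set} is
a union of finitely many progressions, finitely many cascades and a
finite set.
\end{definition}

\begin{thmB}[\cite{blo}]
The set of periods of a continuous graph map differs from a standard set
by finitely many numbers.
\end{thmB}

In dimension two nothing like this is true in general, since every set
containing $1$ is the set of periods of a homeomorphism of the disk.
However, smooth maps that contract area are expected to behave like
one-dimensional ones. Let $D$ be a closed disk. A \emph{dissipative
diffeomorphism} of $D$ is a $C^2$ embedding $f:D\to\inte D$ with
$|\det Df|<1$; it may preserve or reverse orientation. A \emph{sink} is a
cycle both of whose eigenvalues have modulus less than $1$. An ergodic
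measure not carried by a sink has Lyapunov exponents
$\lambda^-<0\le\lambda^+$, so almost every point $x$ has a
one-dimensional stable manifold $W^s(x)$.

\begin{definition}[Mild dissipation \cite{cp,cpt}]
A dissipative diffeomorphism is \emph{mildly dissipative} if for every
ergodic measure not carried by a sink, almost every $x$ lies on an arc
$W(x)\subset W^s(x)$ that has both endpoints in $\partial D$ and lies
otherwise in $\inte D$. We call $W(x)$ the \emph{wall} of $x$.
\end{definition}

This class was introduced by Crovisier and Pujals \cite{cp}. It contains
$C^2$-open sets of diffeomorphisms, and the H\'enon maps with Jacobian of
modulus less than $1/4$, restricted to a trapping disk. Crovisier, Pujals
and Tresser \cite{cpt} proved that if such a map has \emph{zero entropy},
then its set of periods is a finite union of cascades and a finite set.
This settled a conjecture of Tresser in that class. For positive entropy,
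Katok's theorem \cite{kat} puts one progression into $\Per(f)$, but it
says nothing about the other periods. Those could a priori come from
infinitely many sinks, horseshoes and renormalization domains, with
unrelated periods. We show that they cannot be unrelated.

\begin{thmM}
If $f$ is a mildly dissipative diffeomorphism of the disk, then $\Per(f)$
differs from a standard set by finitely many numbers. This standard set
contains a progression if and only if $f$ has positive topological
entropy. Conversely, every standard set containing $1$ is the set of
periods of a mildly dissipative diffeomorphism of class $C^\infty$.
\end{thmM}

The following forcing statements are immediate from the form of standard
sets.

\begin{corollary}
Let $f$ be mildly dissipative.
\begin{enumerate}
\item There is $N=N(f)$ such that if $f$ has a period whose odd part
exceeds $N$, then all multiples of this period are periods of $f$.
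\item If $f$ has infinitely many pairwise coprime periods, then it has
all periods except finitely many.
\item The set $\Per(f)$ has a rational density, which is zero if and only
if the entropy is zero.
\end{enumerate}
\end{corollary}

For H\'enon maps no trapping disk is needed.

\begin{corollary}\label{c:henon}
Let $c\in\mathbb R$ and $0<|b|<1/4$. Then the set of periods of the map
$(x,y)\mapsto(x^2+c-by,\,x)$ of $\mathbb R^2$ differs from a standard set
by finitely many numbers.
\end{corollary}

A mildly dissipative map is semiconjugate to a map of a real tree
\cite{cp}, but Main Theorem does not follow from this. That tree may have
infinitely many branching points, and on such trees arbitrary sets of
periods containing $1$ occur. Our proof uses towers instead. The walls of
a cycle give it a tree pattern, and hence block structures. We take a
sequence of long cycles and look at its limit measure. If this measure
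has no positive exponent, most walls are parallel. Then the towers have
bounded entries, and all but boundedly many entries equal $2$, until a
horseshoe appears. If the measure has a positive exponent, we find one
horseshoe whose period divides infinitely many periods in the sequence.
The main difficulty in this case is that the cycles need not be
homoclinically related to anything fixed.

Several tools come from earlier work. Lemma~\ref{l:limbs} adapts the
``no division'' argument of Alsed\`a and Ye \cite{ay} for trees. Uniform
stable manifolds are used in \cite{cp}, and in \cite{cpt} they serve to
bound deep renormalization periods. Quadrilaterals are used as in
\cite{bcs}. Lemmas~\ref{l:loop} and~\ref{l:return} are related to
\cite{pix,hw,aly} and to the no-cycle theorem of \cite{cpt}, which
produces positive entropy; here we have to control the period of the
horseshoe. We do not use the main theorems of \cite{cpt}, and for $C^2$
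maps we obtain a new proof of their result on periods. We do not prove
Main Theorem for all dissipative diffeomorphisms, and our bounds are not
effective.

The paper is organized as follows. Section~\ref{s:prelim} contains
preliminaries. In Section~\ref{s:branches} we obtain periods from
unstable manifolds. Section~\ref{s:towers} deals with towers of cycles,
and Section~\ref{s:long} with sequences of long cycles. Main Theorem and
Corollary~\ref{c:henon} are proved in Section~\ref{s:main}.

\section{Preliminaries}\label{s:prelim}

From now on $f$ is mildly dissipative. Put $\beta=\max|\det Df|<1$ and
$\Lambda=\bigcap_t f^t(D)$. Then $f(\Lambda)=f^{-1}(\Lambda)=\Lambda$.
Since $\Lambda$ is a nested intersection of disks and has zero area, no
subcontinuum of $\Lambda$ separates the plane. Points outside $\Lambda$
leave $D$ under backward iteration. So, by ergodicity, mild dissipation
means exactly that for almost every $x$ neither branch of $W^s(x)$ is
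contained in $\Lambda$.

A wall splits $D$ into two \emph{sides}. Walls in different stable
manifolds are disjoint, and $f(W(x))\subset W(f(x))$. An ergodic measure
is \emph{aperiodic} if it is not carried by a cycle. By Poincar\'e
recurrence, it then gives zero mass to every stable or unstable manifold.

\begin{definition}[Full numbers]
A positive integer $k$ is \emph{full} if $\Per(f)$ contains all but
finitely many multiples of $k$.
\end{definition}

\begin{definition}[Loops of rectangles]
A \emph{rectangle} is a closed Jordan domain in $D$ with two disjoint
boundary arcs, called its \emph{ends}. A rectangle $R$ \emph{stretches
across} $R'$ under $f^t$ if every path in $R$ joining the ends has a
subpath whose $f^t$-image lies in $R'$ and joins the ends of $R'$. If
$R_{i-1}$ stretches across $R_i$ under $f^{t_i}$ for $1\le i\le s$, and
$R_s=R_0$, we speak of a \emph{loop at $R_0$} of length $t_1+\dots+t_s$.
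A point $z\in R_0$ \emph{follows} the loop if
$f^{t_1+\dots+t_i}(z)\in R_i$ for all $i$.
\end{definition}

\begin{lemma}[\cite{pz}]\label{l:pz}
Every loop of length $t$ is followed by a fixed point of $f^t$.
\end{lemma}

\subsection{Boxes and unstable branches}

Let $p$ be a periodic point whose orbit is not a sink. Let $g$ be an
iterate of $f$ that fixes $p$ with eigenvalues $0<\kappa<1\le\lambda$;
then $\kappa\lambda<1$. By the theory of normally attracting manifolds
\cite{hps,pt}, there are topological coordinates centered at $p$ in which
\[
g(u,v)=(\varphi(u),v/2),\qquad\varphi\text{ increasing}.
\]
The vertical lines are strong stable leaves. Given $\theta>\kappa$ and a
small enough chart, two points on one vertical line approach each other
at the rate $\theta^j$ while their orbits remain in the chart.

Both halves of the vertical axis contain points outside $\Lambda$, and by
invariance such points accumulate on $p$. So there are arbitrarily small
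sets $B=[-u_0,u_0]\times[v^-,v^+]$, with $v^-<0<v^+$, whose top and
bottom miss $\Lambda$, and which meet $W(p)$ only in the vertical axis
and the orbit of $p$ only in $p$. We call $B$ a \emph{box} at $p$.

\begin{enumerate}
\item[(B1)] If a continuum in $\Lambda$ is not contained in $B$, then
each of its points in $B$ is joined to the left or right side of $B$ by
a subcontinuum lying in $B$.
\end{enumerate}

Suppose that $\varphi(u)>u$ for small $u>0$. Then the forward images of
the right half of the horizontal axis form a ray $\Gamma\subset\Lambda$,
called an \emph{unstable branch} at $p$. The left half is treated in the
same way; when we discuss a branch, we always place it on the right.
Distinct branches are disjoint. The sets $\{u>0,v>0\}$ and
$\{u>0,v<0\}$ are the \emph{quadrants} of $\Gamma$. A set
\emph{accumulates in a quadrant} if it has points in this quadrant
arbitrarily close to $p$. The next property is clear from the
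coordinates.

\begin{enumerate}
\item[(B2)] If a continuum in $B$ has a point on the vertical axis and a
point with $u>0$, then its high $g$-iterates contain continua in $B$
joining the vertical axis to the right side. These converge to the right
half of the horizontal axis.
\end{enumerate}

\begin{definition}[Links]
For unstable branches $\Gamma',\Gamma$ we write $\Gamma'\to\Gamma$, and
speak of a \emph{link}, if $\Gamma'$ contains an arc in a box of $\Gamma$
that joins the vertical axis to the right side. A \emph{loop of links} is
a string $\Gamma_1\to\dots\to\Gamma_r\to\Gamma_1$, where $r\ge1$.
\end{definition}

By (B2), applied to an iterate preserving both branches, this does not
depend on the box. Moreover, the following hold.

\begin{enumerate}
\item[(B3)] If $\Gamma'\to\Gamma$, then $\Gamma\subset\overline{\Gamma'}$.
\item[(B4)] If $\Gamma'$ has points on both sides of $W(p)$, then
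$\Gamma'\to\Gamma$ for every unstable branch $\Gamma$ at $p$.
\end{enumerate}
To get (B4), take arcs of $\Gamma'$ that leave $W(p)$ into the two sides.
A high iterate maps short initial pieces of them into the two halves of
$B$, and (B2) applies.

\subsection{Cycles that are not sinks}

The next lemma is a version of an index argument of Franks \cite{fra}.

\begin{lemma}\label{l:sinks}
If $1<n\in\Per(f)$ and all cycles of period $n$ are sinks, then $n$ is
even and $n/2\in\Per(f)$.
\end{lemma}

\begin{proof}
Suppose not. Approximate $f$ in the $C^1$ topology by dissipative maps
$f_j$ whose cycles of periods at most $n$ are hyperbolic. Call a saddle a
\emph{flip} if its unstable eigenvalue is negative, and \emph{direct}
otherwise. All Lefschetz numbers of iterates of $f_j$ equal $1$. M\"obius
inversion gives, for the numbers of cycles of the indicated periods,
\begin{equation}\label{e:index}
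\#\text{sinks}(n)+\#\text{flips}(n)
=\#\text{direct}(n)+\#\text{flips}(n/2).
\end{equation}

Suppose that points of a fixed $f_j$-period converge to a point $z$ of
$f$-period $d$. Then that period is $d$ or $2d$. This is clear if $z$ is
a sink. Otherwise the $f_j^d$-orbits of these points lie on a center
curve, on which $f_j^d$ is monotone. Since $n/2\notin\Per(f)$, for large
$j$ all cycles of $f_j$ of period $n$ are close to cycles of $f$ of
period $n$. So they are sinks, and there is at least one. Flips of period
$n/2$ can converge only to a point $z$ of period $n/4$ with real
eigenvalues. This is impossible, since $Df^{n/2}(z)$ then has positive
eigenvalues. We get a contradiction with \eqref{e:index}.
\end{proof}

\section{Unstable branches and full numbers}\label{s:branches}

In the first two lemmas, $\Gamma$ is an unstable branch at $p$, and $g$
and $B$ are as above. We take $g$ orientation preserving, and we state
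the lemmas for the upper quadrant $Q$. First we show that something
contracting always crosses $\Gamma$.

\begin{lemma}\label{l:fence}
There is a continuum $V\subset B\cap\{u>0\}$ that joins the horizontal
axis to the top of $B$, and whose iterates converge uniformly to a cycle.
\end{lemma}

\begin{proof}
Consider two possibilities.
\begin{enumerate}
\item[(a)] $\Gamma$ meets an open set whose iterates converge locally
uniformly to a cycle.
\item[(b)] $\Gamma$ has points on both sides of the wall of a periodic
point $q$.
\end{enumerate}
In case (a), the preimages of this open set contain a short vertical
segment starting on the horizontal axis of $B$. In case (b), there are
$j$ and a thin rectangle $[u',u'']\times[0,\eta]$ whose vertical sides
are mapped by $g^j$ to different sides of $W(q)$. Then $g^{-j}(W(q))$
contains a continuum joining the top and the bottom of this rectangle. In
both cases a further preimage contains $V$.

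Suppose that neither (a) nor (b) holds. Put $A=\overline\Gamma$ and
$F=A\cap\Fix(g)$. No point $q\in F$ is a sink, and $A$ lies in the
closure $H_q$ of one side of $W(q)$. Take a small box at $q$ for $g^2$,
with $H_q$ on the right. By (B1), $A$ crosses its right half. If
$\varphi$ had a fixed point in $(0,u_0)$, the vertical segment through it
would lie in the basin of a sink or in a wall, and we would get (a) or
(b). If $\varphi(u)<u$ on $(0,u_0)$, we would get (a). So the right half
is repelling and $q$ is isolated in $H_q\cap\Fix(g)$. In particular $F$
is finite.

The set $H=\bigcap_{q\in F}H_q$ is a closed disk, and
$F\subset\partial H$. Since $A$ does not separate the plane, it has an
open disk neighborhood $U$ with $U\cap H\cap\Fix(g)=F$. Every closed
curve in $(U\cap H)\sm F$ can be pushed into $U\cap\inte H$, where it is
contractible. The set $A\sm F$ is connected, because $\Gamma$ is dense in
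it. Extend $g$ to a homeomorphism of the plane. As in \cite{bro}, it
follows that $A\sm F$ lifts homeomorphically to the universal cover of
its component of $\mathbb R^2\sm\Fix(g)$, and that some lift of $g$
preserves the lifted set. This lift is an orientation preserving
homeomorphism of a plane without fixed points. By Brouwer's theorem its
orbits have no accumulation points. Hence every forward $g$-orbit in $A$
converges to a point $q\in F$. Since the right half at $q$ is repelling,
the orbit lies in $W^s(q)$.

Thus, an arc $\alpha\subset\Gamma$ from a point $z$ to $g^2(z)$ is
covered by the countably many disjoint crosscuts of $D$ that make up the
manifolds $W^s(q)$, $q\in F$. By Sierpi\'nski's theorem it lies in one of
them. Then $\bigcup_j g^{2j}(\alpha)\subset\Lambda$ contains a half of a
local stable manifold of $q$, a contradiction.
\end{proof}

\begin{lemma}\label{l:encl}
Let $A\subset\Lambda$ be a continuum with $g(A)=A$.
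\begin{enumerate}
\item If $A$ has points of $B$ with arbitrarily small $u>0$, then
$\Gamma\subset A$.
\item If $A$ accumulates in $Q$, then $A$ contains a point of the
vertical axis other than $p$.
\item If $A$ accumulates in $Q$, there is a compact set $E$, whose
iterates converge uniformly to a finite union of cycles, with the
following property. If $x\in Q$ is close to $p$, then every arc from $x$
to $\partial D$ meets $E$ or $A\sm\{x\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Apply (B1) to those points. Either one of them is joined to the left
side, or all are joined to the right side and we pass to a limit. In both
cases $A$ contains a continuum as in (B2). So $\Gamma\subset A$.

(2) Iterate the points of $A\cap Q$ backward until they reach
$B'=[-u_1,u_1]\times[v^+/2,v^+]$. For small $u_1$ the top and the bottom
of $B'$ miss $\Lambda$, so the argument for (1) works in $B'$. By (B2) we
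get a continuum $S\subset A\cap B$ that joins the vertical axis to the
right side and lies above the horizontal axis.

(3) Let $E$ be the union of the vertical axis of $B$ and the continuum
$V$ from Lemma~\ref{l:fence}. An arc starting at $x$ has to leave
$Q\cap B$. If it avoids both axes, it leaves through the top or the right
side. Since $x$ is close to $p$, it then meets $S$ or $V$. By (1), the
right half of the horizontal axis lies in $A$.
\end{proof}

Links may be tangencies. The next lemma shows that, thanks to
dissipation, a loop of links still produces periods.

\begin{lemma}\label{l:loop}
Let $\Gamma_1\to\dots\to\Gamma_r\to\Gamma_1$ be a loop of links, and let
$L$ be an even number such that $f^L$ preserves each $\Gamma_j$. If the
closure of $f^k(\Gamma_1)$ contains $\Gamma_1$, then $\gcd(k,L)$ is full.
\end{lemma}

\begin{proof}
Put $g=f^L$. For $\Gamma_j$ choose a box $B_j$ at its periodic point
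$p_j$, and numbers $\theta_j<1<\Theta_j$ with $\theta_j\Theta_j<1$, so
that near $B_j$ the map $g$ contracts vertical lines at the rate
$\theta_j$ and is $\Theta_j$-Lipschitz in an adapted norm. In each box
put $u_T=\varphi^{-T}(u_0)$. Let $R_j(T,T')$ be the part of $B_j$ where
$u_{T'}\le u\le u_T$. It is a rectangle with vertical ends. Choose $c$
and $m$ so that each link is realized by the $g^m$-image of a subsegment
of $[u_c,u_0]\times\{0\}$. Write $R_j(T)=R_j(T,T+c)$.

A path joining the ends of $R_j(T)$ has a subpath whose $g^{T+m}$-image
follows the arc of the link $\Gamma_j\to\Gamma_{j+1}$ within distance
$O(\theta_j^T)$. For large $T$ this image passes between the top and the
bottom of $B_{j+1}$. It starts within $O(\theta_j^T)$ of the vertical
axis and ends where $u>u_1$. A point at distance $\rho$ from the axis has
$u<u_{T''}$, provided that $\rho\,\Theta_{j+1}^{T''}$ is less than a
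fixed constant. Hence, for large $T$, the rectangle $R_j(T)$ stretches
across $R_{j+1}(T',T'')$ whenever $1\le T'<T''$ and
\[
T''\log\Theta_{j+1}\le T\log(1/\theta_j)-\mathrm{const}.
\]
Since $\log(1/\theta_j)>\log\Theta_j$, one trip around the loop
multiplies the attainable value of $T''$ by a definite factor greater
than $1$. Repeating the trip, we find $T_0\ge1$ such that
\begin{equation}\label{e:deep}
\begin{gathered}
\text{for } T\ge T_0,\ R_1(T)\text{ stretches across every }
R_1(T',T''),\ T'\ge1,\\
\text{under some power of } g.
\end{gathered}
\end{equation}

Put $R=R_1(T_0)$. Under some $g^t$ it stretches across
$R_1(T_0,T_0+c+1)$, and hence across both $R$ and $R_1(T_0+1)$. The
latter stretches across $R$ under $g$. So there are loops at $R$ of
lengths $tL$ and $(t+1)L$.

The branch $f^k(\Gamma_1)$ has points in $B_1$ with arbitrarily small
$u>0$. By (B1) it contains an arc in $B_1$ that crosses some $R_1(T)$,
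$T\ge T_0$, with endpoints outside this rectangle. As in the second
paragraph, some $R_1(T',T'')$ then stretches across $R_1(T)$ under an
iterate $f^s$ with $s\equiv k\pmod L$. By \eqref{e:deep} there is a third
loop at $R$, of length congruent to $k$ modulo $L$.

It remains to control least periods. The set $R$ is compact and misses
the orbit of $p_1$. So there is a neighborhood $U$ of $p_1$ that is not
visited by a point while it follows one of the three loops. By
\eqref{e:deep} there is a fourth loop, passing through $R_1(T)$ with $T$
so large that every point following it does visit $U$. Let $M$ be its
length, a multiple of $L$. Every large multiple $n$ of $\gcd(k,L)$ is the
length of a loop that consists of the fourth loop, taken once, and copies
of the other three. The fixed point of $f^n$ given by Lemma~\ref{l:pz}
visits $U$ at some time in $[0,M]$, and at no time in $(M,n)$. If $n>2M$,
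its least period is $n$.
\end{proof}

Now we show that a branch returning to its own origin gives rise to a
loop of links.

\begin{lemma}\label{l:return}
Let $\Gamma$ be an unstable branch at $p$, and suppose that
$A=\overline\Gamma$ accumulates in a quadrant of $\Gamma$. Then some loop
of links contains a branch whose closure is $A$.
\end{lemma}

\begin{proof}
Let $g$ be an even iterate of $f$ preserving $\Gamma$. Call a periodic
point $q\in A$ \emph{extreme} if it is not a sink and $A$ lies in the
closure of one side of $W(q)$. If $p$ is not extreme, then
$\Gamma\to\Gamma$ by (B4), and we are done. Assume that $p$ is extreme.

\emph{Step 1. There are finitely many extreme points.}
Extend $g$ to the sphere. It acts on the circle of prime ends of the
complement of $A$, preserving the cyclic order (see \cite{mat}). If $q$
is extreme, one open half of a box at $q$ misses $A$. The arcs landing at
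$q$ through this half define a periodic prime end. The one at $p$ is
fixed. So all periodic prime ends are fixed, and $g(q)=q$.

Suppose that distinct extreme points $q_1,q_2,\dots$ converge. We may
assume that they lie in this order on the horizontal axis of a box at
their limit. By (B1), applied to $q_3$, the set $A$ crosses the vertical
segment through $q_2$ or $q_4$. This segment is a part of a wall, so we
get a contradiction.

\emph{Step 2. Let $\Delta\subset A$ be a branch at an extreme point $q$,
and let $A$ accumulate in a quadrant of $\Delta$. Then there is a branch
$\Delta'\subset A$ with $\Delta'\to\Delta$.}

By Lemma~\ref{l:encl}(2), one half of the vertical axis at $q$ contains
points of $A$. It also contains points outside $\Lambda$. So it contains
a compact arc $\tau$ that meets $A$ only in one endpoint $y$, and whose
other endpoint is outside $\Lambda$. Put $y_j=g^{-j}(y)$. For large $j$
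the set $g^{-j}(\tau)$ contains an arc $\tau_j$ from $y_j$ to a point
$w_j\in\partial D$. These arcs are disjoint, and they define a backward
orbit of prime ends. Since there is a fixed prime end, this orbit is
monotone. Hence the sequence $(w_j)$ is monotone on $\partial D$.

Suppose that the set of limit points of $(y_j)$ contains no periodic
point. Then it carries an aperiodic ergodic measure $\nu$ of $g$.
Uncountably many disjoint walls pass through $\nu$-typical points of the
support of $\nu$. If each of them had a side missing this support, those
sides would be uncountably many disjoint open sets. So one such wall has
points of the support on both sides. It misses all $\tau_j$. Therefore
the points $w_j$ change sides infinitely often, a contradiction.

So a subsequence of $(y_j)$ converges to a periodic point $q'\in A$,
which is not a sink. Take a box at $q'$. The forward orbit of $y_j$
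reaches $y$, which is not periodic. Hence the terms of the subsequence
close to $q'$ are off the vertical axis, in a repelling half. Suppose
that infinitely many of them lie in a quadrant. Then by
Lemma~\ref{l:encl}(3) infinitely many $\tau_j$ meet $E$, that is, $\tau$
meets $g^j(E)$ for infinitely many $j$. This is impossible, since $\tau$
is compact and contains no periodic points. Thus these terms lie on the
horizontal axis, and $y$ belongs to an unstable branch $\Delta'$ at a
point of the orbit of $q'$. By Lemma~\ref{l:encl}(1), $\Delta'\subset A$.

Take a small box of $\Delta$. The branch $\Delta'$ meets its vertical
axis, is not contained in it, and misses its open left half. By (B1),
$\Delta'\to\Delta$.

\emph{Step 3.} Apply Step~2 to $\Delta=\Gamma$. If $\Delta'=\Gamma$, we
have a loop. If the origin of $\Delta'$ is not extreme, then
$\Gamma\to\Delta'$ by (B4), and again we have a loop through $\Gamma$.
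Otherwise, $\Gamma$ is disjoint from $\Delta'$ and dense in $A$, so $A$
accumulates in a quadrant of $\Delta'$. Then we apply Step~2 to
$\Delta'$, and so on. Either we get a loop through $\Gamma$, or, by
Step~1, some branch repeats and we get a loop of branches contained in
$A$. Each of these is joined to $\Gamma$ by a string of links, so by (B3)
its closure is $A$.
\end{proof}

The last two lemmas of this section concern hyperbolic measures.

\begin{lemma}\label{l:quad}
Let $\nu$ be an aperiodic ergodic measure with $\lambda^+>0$. There are a
full number $L$ and an open set $\Omega$ with $\nu(\Omega)>0$, such that
if $\Omega$ contains a point of period $n$, then $\gcd(n,L)$ is full.
\end{lemma}

\begin{proof}
We recall the construction of quadrilaterals from
\cite[Proposition~2.19]{bcs}. The local invariant manifolds of the points
of a small Pesin block form two transverse laminations, whose leaves have
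measure zero. So two stable and two unstable leaves bound a quadrilateral
of positive measure, as small as we wish. By Katok's closing lemma
\cite{kat}, they can be replaced by nearby local manifolds of
homoclinically related saddles. By the inclination lemma, they can then
be replaced by arcs of $W^s(q)$ and of one branch $\Gamma$ at a single
saddle $q$, with $\Gamma\to\Gamma$. Repeating this on a smaller scale, we
obtain such an open quadrilateral $\Omega$ whose closure misses the orbit
of $q$. Let $L$ be even with $f^L(\Gamma)=\Gamma$. By Lemma~\ref{l:loop},
$L$ is full.

Let $x\in\Omega$ have period $n$, and put $t=n(1+jL)$ with $j$ large. The
set $f^t(\Omega)$ contains $x$ and has smaller area than $\Omega$. So its
boundary meets $\Omega$. Its stable sides are close to the orbit of $q$.
Hence an arc of $f^t(\Gamma)=f^n(\Gamma)$ has a point in $\Omega$ and a
point outside $\overline\Omega$. If $f^n(\Gamma)\ne\Gamma$, this arc
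misses $\Gamma$, so it crosses a stable side of $\Omega$. Iterating this
crossing into a box at $q$ we get $f^n(\Gamma)\to\Gamma$. In both cases
the closure of $f^n(\Gamma)$ contains $\Gamma$, and Lemma~\ref{l:loop}
applies.
\end{proof}

\begin{lemma}\label{l:horse}
Let a rectangle $R$ stretch across itself under $f^t$ for all large
$t\in k\N$. Suppose that there are two loops at $R$, of the same length
$s\in k\N$, such that no point follows both. Then $k$ is full.
\end{lemma}

\begin{proof}
Let $K_0,K_1$ be the disjoint compact sets of points following the two
loops. Fix a sequence $\omega\in\{0,1\}^{\N}$ that is generic for the
$(\frac12,\frac12)$ Bernoulli measure. For a large prime $m$, write
$km=js+t$ with $t$ large but bounded. By Lemma~\ref{l:pz} there is a
fixed point $z_m$ of $f^{km}$ with $f^{is}(z_m)\in K_{\omega_{i+1}}$ for
$0\le i<j$. Along a subsequence, the uniform measures on these $j$ points
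converge to an $f^s$-invariant measure that has the Bernoulli measure as
a factor. So the orbits of $z_m$ accumulate on the support of an ergodic
measure $\nu$ of positive entropy. By Ruelle's inequality,
Lemma~\ref{l:quad} applies to $\nu$. For some prime $m>L$ the orbit of
$z_m$ meets $\Omega$. Its period $n$ divides $km$, so the full number
$\gcd(n,L)$ divides $k$.
\end{proof}

\section{Towers of cycles}\label{s:towers}

Let $P$ be a cycle of period $n$ that is not a sink. Identify $P$ with
$\Z/n\Z$ so that $f$ adds $1$. The walls of the points of $P$ are
disjoint. Let $\T$ be their dual tree. Its vertices are the components of
the complement of the walls, and its edges are the points of $P$. We say
that $y$ is \emph{between} $x$ and $z$ if $W(y)$ separates $x$ from $z$.
This defines \emph{convex} subsets of $P$. For $x\ne z$, let $R(x,z)$ be
the closed region between $W(x)$ and $W(z)$. It is a rectangle with these
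walls as ends.

For $S\subset P$, let $S_0$ be the convex hull of $S$, and let $S_{t+1}$
be the convex hull of $S_t+1$. If a connected set meets the walls of all
points of $S$, then its $f^t$-image meets the walls of all points of
$S_t$. Therefore
\begin{equation}\label{e:cover}
\text{if } x',z'\in\{x,z\}_t,\text{ then } R(x,z)
\text{ stretches across } R(x',z')\text{ under } f^t.
\end{equation}

\begin{definition}[Levels and blocks]
A divisor $k$ of $n$ is a \emph{level} of $P$ if all residue classes
modulo $k$ are convex. These classes are the \emph{blocks} of level $k$.
\end{definition}

Levels correspond to the periods of block structures in \cite{bm}, and
the ratios of successive levels correspond to the entries of the tower.

Let $X$ be a block of a level $k<n$. In the dual tree of the walls of
$X$, orient each edge $x$ toward $x+k$. There is a vertex all of whose
edges $x_1,\dots,x_l$ point to it; fix such a vertex. The \emph{limb}
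$X_a$ consists of $x_a$ and all points of $X$ that $x_a$ separates from
this vertex. The limbs partition $X$, and $x_a+k\in X_{\sigma(a)}$ for
some $\sigma(a)\ne a$.

\begin{lemma}\label{l:limbs}
Either $k$ is full, or there is a level $km$, $m\ge2$, such that each
limb of $X$ lies in one block of level $km$.
\end{lemma}

\begin{proof}
Assume that there is no such level. In other words, no proper subgroup of
$k\Z/n\Z$ with convex cosets contains all differences of points of a
common limb.

Let $M\ge l$ be a multiple of the lengths of all cycles of $\sigma$. Give
the points of $X_a$ the \emph{color} $\sigma^M(a)$. There are at least
two colors, because $\sigma$ has no fixed points. If a convex set
$S\subset X$ meets different limbs $X_a,X_b$, then it contains $x_a$ and
$x_b$. So, if these limbs have different colors, then for all $t$ the set
$S_{tk}$ contains $x_{\sigma^t(a)}$ and $x_{\sigma^t(b)}$, which again
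have different colors.

Call a pair $S=\{x,z\}$ with $z-x\in k\Z/n\Z$ \emph{splitting} if some
$S_t$ is a subset of $X$ with more than one color. This depends only on
$z-x$. We have $\{x,z\}_t\subset\{x,y\}_t\cup\{y,z\}_t$, since the union
of two intersecting convex sets is convex. Hence the differences that are
not splitting form a subgroup of $k\Z/n\Z$. It is proper, and its cosets
are convex, because $\{x,y\}_t\subset\{x,z\}_t$ if $y$ is between $x$ and
$z$. By our assumption there is a splitting pair $\{x_a,x\}$ with
$x\in X_a$. Take $x_b$ whose color differs from that of $x_a$. Then
$\{x_b,x_a\}$ is also splitting, and $x_a$ is between $x_b$ and $x$.

We claim that $S_t=X$ for every splitting pair $S\subset X$ and all large
$t\in k\N$. Some $S_t$ contains a pair $I=\{x_i,x_j\}$, where $i\ne j$
are periodic for $\sigma$. Since $I_{Mk}\supset I$, the sets $I_{tMk}$
increase to a set $Y$ with $Y_{Mk}=Y$. The cardinality of $Y_t$ cannot
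decrease, so $Y_t=Y+t$ for all $t$. Thus all translates of $Y$ are
convex, and those contained in $X$ meet at least two limbs. Let $y\in Y$
and $z\in X_e$. The translate $Y+(z-y)$ contains $z$, so it contains
$x_e$. This means that $y+(x_e-z)\in Y$. Hence the stabilizer of $Y$
contains all differences of points of a common limb. The stabilizer
equals $\bigcap_{y\in Y}(Y-y)$, so its cosets are convex. By our
assumption it is $k\Z/n\Z$. So $Y=X$, which proves the claim.

Put $R=R(x_b,x_a)$ and $R'=R(x_a,x)$. By \eqref{e:cover}, each of them
stretches across both under $f^t$, for all large $t\in k\N$. Choose such
a $t$ with $x_a+t=x$. No point follows both loops $R,R,R$ and $R,R',R$
with steps $f^t$. Indeed, $R\cap R'=W(x_a)$, and
$f^t(W(x_a))\subset W(x)$ misses $R$. By Lemma~\ref{l:horse}, $k$ is
full.
\end{proof}

A \emph{chain} is a subset of $P$ that lies on one path in $\T$. If most
of $P$ lies on few chains, the tower has little room for entries other
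than $2$.

\begin{lemma}\label{l:count}
Suppose that at least $9n/10$ points of $P$ lie in the union of $C$
chains, and that $n>100C^2$. Then either $n$ has a full divisor whose odd
part is at most $27C^2$, or $n$ is even and $n/2\in\Per(f)$.
\end{lemma}

\begin{proof}
Call the points of these chains \emph{regular}. Let $\T'$ be the smallest
subtree of $\T$ containing all regular edges. It has at most $2C$ leaves.
So the degrees of its branching vertices add up to at most $6C$.

Let $k<n$ be a level that is not full. For at least $7k/10$ of its
blocks, more than $2/3$ of the points are regular. Take such a block $X$,
and let $km$ be the level given for $X$ by Lemma~\ref{l:limbs}. Regular
points occur in more than $2m/3$ subblocks of $X$, and hence in $s>2m/3$
limbs. Suppose that $m\ge3$, so that $s\ge3$. The edges $x_a$ of these
$s$ limbs belong to $\T'$. No point of $P$ is between two of them, since
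$X$ is convex. So they meet at one vertex, a branching vertex of $\T'$.
Different blocks contribute different edges. It follows that $m\ge3$ for
at most $2C$ of our blocks, and that always $m<9C$.

Thus we can pass from $k$ to a level $km$ with $2\le m<9C$, and with
$m=2$ if $k>3C$. Start from $k=1$ and continue until we reach a full
level or $n$. All levels obtained have odd parts at most $27C^2$. If we
reach a full level, we are done. Otherwise the last step is from $n/2$ to
$n$.

In that case the two edges of each block $\{t,t+n/2\}$ meet at a vertex
of $\T$. Call the block \emph{simple} if this vertex has degree $2$. At
most $n/10$ blocks contain a point that is not regular. Among the other
blocks, at most $3C$ have a branching vertex of $\T'$ as their vertex,
and at most $n/10$ of the rest have an edge of $\T\sm\T'$ attached to
their vertex. Since $n/5+3C<n/4$, more than half of the blocks are
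simple. The rectangles $R_t=R(t,t+n/2)$ of distinct simple blocks are
disjoint.

By \eqref{e:cover} and Lemma~\ref{l:pz} there is a fixed point $z$ of
$f^{n/2}$ with $f^t(z)\in R_t$ for all $t$. If $0<d<n/2$, there is $t$
such that the blocks of $t$ and $t+d$ are both simple. Then
$f^t(z)\ne f^{t+d}(z)$. So $z$ has period $n/2$.
\end{proof}

\section{Long cycles}\label{s:long}

In this section $P_i$ are cycles that are not sinks, with periods
$n_i\to\infty$. We assume that their invariant probability measures
$\mu_i$ converge to a measure $\mu$. It gives no mass to sinks, since
long cycles stay away from any given sink. Let $\lambda^+(x)$ be the
upper Lyapunov exponent, defined $\mu$-almost everywhere. Then the
bounded functions $\frac1L\log^+\|Df^L\|$ converge almost everywhere to
$\lambda^+\ge0$.

\subsection{Positive exponents}

\begin{proposition}\label{p:pos}
If $\lambda^+>0$ on a set of positive measure, then some full number
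divides infinitely many $n_i$.
\end{proposition}

\begin{proof}
Suppose first that the aperiodic ergodic components of $\mu$ with
$\lambda^+>0$ have positive total mass. Apply Lemma~\ref{l:quad} to one
of them whose support lies in that of $\mu$. For large $i$ the cycle
$P_i$ meets $\Omega$, so $\gcd(n_i,L)$ is full, and we are done.

Otherwise the set where $\lambda^+>0$ is, up to measure zero, a countable
union of saddle cycles. Choose a finite union $\Sigma$ of them, and then
a large multiple $L$ of twice their periods, so that $g=f^L$ satisfies
\begin{equation}\label{e:small}
\int_{D\sm\Sigma}\psi\,d\mu<\tfrac12\,\mu(\Sigma)\,L\,|\log\beta|,
\qquad\text{where }\ \psi(x)=\sup_{|y-x|\le\delta}\log^+\|Dg(y)\|
\end{equation}
and $\delta$ is small. Near each point of $\Sigma$ there are $C^1$
coordinates in which $g(u,v)=(\lambda u,\kappa v)$ \cite{har}. Here
$\lambda\kappa\le\beta^L$. Passing to a subsequence, we may assume that
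each quadrant at each point $p\in\Sigma$ is of one of two kinds. Either
it contains points $x_i\in P_i$ with $x_i\to p$, and then we call it
\emph{used}, or all $P_i$ miss it near $p$. Let $U$ be the union of the
closures of the branches at points of $\Sigma$ that have a used quadrant.

\emph{Step 1. The set $U$ accumulates in some used quadrant.}
Suppose not. Choose $r$ so small that, in the squares $|u|,|v|\le2r$, the
set $U$ misses the used quadrants and all $P_i$ miss the others. Put
$h(x)=\min\{\dist(x,U),\delta\}$. Since $U$ is invariant under $f$ and
$P_i$ meets used quadrants, $h>0$ on $P_i$ for large $i$. Moreover,
\begin{equation}\label{e:step}
\log h(g(x))-\log h(x)\le\psi(x).
\end{equation}

A \emph{passage} of length $T$ is a maximal string $x,g(x),\dots,g^T(x)$
of points of $P_i$ in one of the squares $|u|,|v|\le r$. At its first
point $|v|\ge\kappa r$ and $|u|\ge\lambda^{-T-1}r$. As $U$ misses the
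quadrant, $h(x)\ge\mathrm{const}\cdot\lambda^{-T}$. At its last point
$|v|\le\kappa^Tr$. As $U$ contains the adjacent branch,
$h(g^T(x))\le\mathrm{const}\cdot\kappa^T$. So there is $T_0$ such that
along every passage of length $T\ge T_0$ the function $\log h$ drops by
at least $\frac12TL|\log\beta|$.

There is an open neighborhood $G$ of $\Sigma$ such that all steps
$x\mapsto g(x)$ with $x\in P_i\cap G$ belong to such passages. Add the
increments of $\log h$ over all points of $P_i$, using \eqref{e:step}
outside these passages. The sum is zero, so
\[
0\le-\tfrac12L|\log\beta|\,\mu_i(G)+\int_{D\sm G}\psi\,d\mu_i.
\]
Letting $i\to\infty$ we get a contradiction with \eqref{e:small}.

\emph{Step 2.} Thus there is a branch $\Gamma$ at a point $p\in\Sigma$,
with a used quadrant $Q$, such that $A=\overline\Gamma$ accumulates in a
used quadrant $Q'$ at some $p'\in\Sigma$. Take $x_i\in P_i\cap Q'$ with
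$x_i\to p'$, and apply Lemma~\ref{l:encl}(3) at $p'$. For large $i$ the
wall $W(x_i)$ misses $E$, because its iterates converge to the long cycle
$P_i$. So $W(x_i)$ meets $A$. Since $A$ is closed and $g$-invariant,
$x_i\in A$.

Choose $a_i$ so that the points $f^{a_i}(x_i)$ lie in $Q$ and converge to
$p$. They belong to both $f^{a_i}(A)$ and $f^{a_i+n_i}(A)$. Pass to a
subsequence on which $a_i\equiv a$ and $n_i\equiv n$ modulo $L$. Then
$f^a(A)$ and $f^{a+n}(A)$ accumulate in $Q$. By Lemma~\ref{l:encl}(1),
both contain $A$. From
$A\subset f^a(A)\subset\dots\subset f^{La}(A)=A$ we get $f^a(A)=A$, and
similarly $f^{a+n}(A)=A$. Hence $A$ accumulates in $Q$, and $f^k(A)=A$
for $k=\gcd(n,L)$.

By Lemma~\ref{l:return} some loop of links contains a branch $\Gamma_1$
with closure $A$. The closure of $f^k(\Gamma_1)$ is also $A$. Apply
Lemma~\ref{l:loop} with a suitable multiple of $L$. We find that $k$ is
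full, and it divides all $n_i$ in our subsequence.
\end{proof}

\subsection{Zero exponents}

We need a uniform stable manifold theorem. It is a variant of
\cite[Theorem~5]{cp} that requires no pinching of the Jacobian. Let $g$
be an iterate of $f$, and let $K>1$ satisfy $|\det Dg|\le K^{-20}$. For
$x\in\Lambda$ and a line $e$ in the tangent plane at $x$, put
\[
J_j(x,e)=|\det Dg^j(x)|\,/\,\|Dg^j(x)|_e\|.
\]
Let $\K$ be the compact set of pairs $(x,e)$ with
$K^{-j}\le J_j(x,e)\le K^j$ for all $j\ge0$.

\begin{lemma}\label{l:arcs}
There is $\delta>0$ such that each $(x,e)\in\K$ has an arc $\gamma(x,e)$
through $x$ with the following properties. It is the graph of a
$\frac1{10}$-Lipschitz function over the segment of radius $\delta$ in
$e$. It depends continuously on $(x,e)$. Its $g^j$-image has diameter
$O(K^{-5j})$.
\end{lemma}

\begin{proof}
At $g^j(x)$ use orthonormal coordinates $(v,u)$, with $v$ along
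$Dg^j(e)$. Nearby orbits satisfy
\[
v_{j+1}=a_jv_j+c_ju_j+F_j(v_j,u_j),\qquad u_{j+1}=b_ju_j+G_j(v_j,u_j).
\]
Here the $c_j$ are bounded, and $F_j,G_j$ are uniformly $C^2$ and vanish
at $0$ together with their derivatives. The definition of $\K$ gives
\[
|b_j\cdots b_s|^{-1}\le K^{j+s+1},\qquad
|a_s\cdots a_{j-1}|\le K^{21s-19j}.
\]
Consider the ball of sequences with $|v_j|,|u_j|\le rK^{-5j}$, with the
corresponding weighted norm. Fix $v_0$ with $|v_0|\le r/2$, and define a
new sequence by
\begin{align*}
\tilde u_j&=-\sum_{s\ge j}(b_j\cdots b_s)^{-1}G_s(v_s,u_s),\\
\tilde v_j&=a_0\cdots a_{j-1}v_0+\sum_{s<j}a_{s+1}\cdots a_{j-1}
\bigl(c_s\tilde u_s+F_s(v_s,u_s)\bigr).
\end{align*}
Then $\tilde u_j=O(r^2K^{-8j})$, and the last sum is $O(r^2K^{-6j})$. The
same estimates show that this operator has Lipschitz constant $O(r)$. For
small $r$ it has a unique fixed point in the ball, which is an orbit. Its
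coordinate $u_0$ is an $O(r)$-Lipschitz function of $v_0$. Continuity in
$(x,e)$ follows from uniqueness.
\end{proof}

\begin{proposition}\label{p:zero}
If $\lambda^+=0$ almost everywhere, there is $C$ such that for all large
$i$ at least $9n_i/10$ points of $P_i$ lie in the union of $C$ chains.
\end{proposition}

\begin{proof}
Put $\varepsilon=|\log\beta|/800$. Choose $g=f^L$ with
$\int\log^+\|Dg\|\,d\mu<\varepsilon L$, and put $K=\exp(40\varepsilon L)$.
Then $|\det Dg|\le K^{-20}$. For $x\in P_i$ let $e(x)$ be the tangent
line to $W(x)$, and put $\chi(x)=\log J_1(x,e(x))$. We have
$\chi\le\log\|Dg\|$. Also $\int\chi\,d\mu_i\ge0$, since $P_i$ is not a
sink. So $\int|\chi|\,d\mu_i\le2\varepsilon L$ for large $i$. By the
maximal ergodic theorem, $(x,e(x))\in\K$ for at least $19/20$ of the
points of $P_i$.

We claim that for $\mu$-almost every $x$, points outside $\Lambda$
accumulate on $x$ along both branches of $W^s(x)$. Let $d(x)$ be the
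larger of the two distances, measured along the branches, from $x$ to the
complement of $\Lambda$. It is finite by mild dissipation, and
$d(f^j(x))\to0$. By Poincar\'e recurrence $d=0$ almost everywhere, as
claimed.

The pairs in $\K$ for which both halves of $\gamma(x,e)$ contain points
outside $\Lambda$ form an open subset of $\K$. For almost every $x$, any
arc $\gamma(x,e)$ lies in $W^s(x)$. So, by the claim, the remaining pairs
project to a compact set of $\mu$-measure zero. Remove from $\K$ all
pairs lying over a small open neighborhood of that set. We get a compact
set $\K'$ that contains $(x,e(x))$ for at least $9/10$ of the points of
$P_i$, if $i$ is large. By compactness there is $t$ such that both halves
of $\gamma(x,e)$ leave $f^t(D)$ for all $(x,e)\in\K'$. Hence, for these
points $x\in P_i$, the crosscut $f^t(W(f^{-t}(x)))$ of $f^t(D)$ is a
subarc of $\gamma(x,e(x))$.

Cover $\K'$ by $C$ sets of very small diameter. For each of them, the
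corresponding arcs are graphs over a common direction, and they cross one
small rectangle inside $f^t(D)$, each exactly once. The arcs of distinct
points of $P_i$ are disjoint, so they are linearly ordered in this
rectangle. The crosscut of each point separates the earlier points from
the later ones in $f^t(D)$. Applying $f^{-t}$, we get $C$ chains.
\end{proof}

\section{Main Theorem}\label{s:main}

The results of the last two sections combine into the following
dichotomy.

\begin{theorem}\label{t:dich}
There is $N$ such that every $n\in\Per(f)$ with $n>N$ satisfies one of
the following:
\begin{enumerate}
\item[(a)] $n$ has a full divisor whose odd part is at most $N$;
\item[(b)] $n$ is even and $n/2\in\Per(f)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that for each $i$ there is a period $n_i>i$ that satisfies
neither (a), with $N=i$, nor (b). By Lemma~\ref{l:sinks} there is a cycle
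$P_i$ of period $n_i$ that is not a sink. Pass to a subsequence along
which the measures $\mu_i$ converge. If the limit has a positive exponent
on a set of positive measure, we get a contradiction with
Proposition~\ref{p:pos}. Otherwise we get a contradiction with
Proposition~\ref{p:zero} and Lemma~\ref{l:count}.
\end{proof}

\begin{theorem}[Direct part of Main Theorem]\label{t:1st}
The set $\Per(f)$ differs from a standard set by finitely many numbers.
This set contains a progression if and only if $f$ has positive entropy.
\end{theorem}

\begin{proof}
For each odd $l\le N$, take the least full number of the form $2^al$, if
there is one. Call the numbers obtained $k_1,\dots,k_s$. The periods
satisfying (a) are those in $k_1\N\cup\dots\cup k_s\N$, and they fill all
but finitely many elements of this union.

Let $S$ be the set of the other periods. If $n\in S$ and $n>N$, then (b)
holds, and $n/2\in S$. So $S$ is contained in the cascades starting at
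the numbers $l\le N$. If $S$ contains infinitely many elements of one of
them, then it contains all its large elements. Hence $S$ is a finite
union of cascades and a finite set.

If the entropy is positive, there is an ergodic measure of positive
entropy, and Lemma~\ref{l:quad} gives a full number. If the entropy is
zero, the hypotheses of Lemmas~\ref{l:loop} and~\ref{l:horse} never hold,
since each of them produces a topological horseshoe. These lemmas were
our only sources of full numbers. So the proof of Theorem~\ref{t:dich}
yields (b) for all large periods, and there is no progression.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:henon}]
Let $h$ be the H\'enon map. For every compactly supported ergodic measure
of $h$ not carried by a sink, both stable branches of almost every point
are unbounded. This follows from Wiman's theorem; see \cite{cp} and
\cite[Section~3.1]{list}. We modify $h$ far from its cycles.

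Take a large $R$ and put $M=R^2+c+1$. Let $\phi$ be a smooth function
such that $\phi(x)=x^2+c$ for $|x|\le R$, $M-1\le\phi(x)\le M$ for
$|x|\ge R$, and $\phi(x)=M$ for $|x|\ge R+1$. The map
$f(x,y)=(\phi(x)-by,x)$ has Jacobian $b$. It sends the disk
$D=[-2M,2M]\times[-3M,3M]$, with rounded corners, into its interior. A
point of $f(D)$ with $|x|\ge R$ is mapped into $\{x>R+1\}$ and stays
there. There $f$ is affine, and the orbit converges to a fixed sink. All
other cycles and ergodic measures of $f$ lie in the square $(-R,R)^2$,
where $f=h$. So do all cycles of $h$. Hence $\Per(f)=\Per(h)\cup\{1\}$.

Follow a stable branch of $h$ until it first meets the boundary of the
square, at a point $(x,y)$. Points with $|x|\ge R\ge|y|$ escape to
infinity under $h$. So this part of the branch is a stable arc for $f$ as
well, and $|y|=R$. The preimage of $(x,y)$ under $f$ has second
coordinate $(\phi(y)-x)/b$, whose modulus is at least $4(M-1-R)>3M$. Thus
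$(x,y)\notin\Lambda$, and $f$ is mildly dissipative. It remains to apply
Theorem~\ref{t:1st}.
\end{proof}

To prove the converse we use the pasting construction described in
\cite[Section~1]{cpt}.

\begin{theorem}[Converse part of Main Theorem]
Every standard set $S$ containing $1$ is the set of periods of a mildly
dissipative $C^\infty$ diffeomorphism of the disk.
\end{theorem}

\begin{proof}
Write $S=\{1\}\cup k_1S_1\cup\dots\cup k_sS_s$, where each $S_j$ is
$\{1\}$, $\N$ or $\{1,2,4,\dots\}$. Each $S_j$ is the set of periods of
an orientation preserving mildly dissipative $C^\infty$ map $h_j$ with
countably many cycles. For $\{1\}$ take a contraction, and for $\N$ an
area-contracting Smale horseshoe with one fixed sink. For
$\{1,2,4,\dots\}$ take a H\'enon map with small $b>0$ at the accumulation
of period doublings \cite{gst,dclm}, modified as in the previous proof.

Given an orientation preserving map with a sink of period $k$, one can
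\emph{paste} another such map $h$ into its basin. That is, one changes
the map in the basin so that all orbits of the basin enter a small disk
of period $k$, on which the return map is smoothly conjugate to $h$. The
sink is then replaced by cycles with periods $k\Per(h)$.

Start with a Morse--Smale map whose cycles are $s$ fixed sinks and $s-1$
fixed saddles. Into the $j$-th sink paste a map whose cycles are a fixed
sink, a saddle of period $k_j$ and a sink of period $k_j$. Such a map is
the composition of the rotation by $2\pi/k_j$ with the time-one map of a
symmetric gradient flow. Choose all these saddles area-contracting.
Finally, paste $h_j$ into the sink of period $k_j$. The resulting map $f$
has $\Per(f)=S$.

Outside the disks carrying the maps $h_j$, the set $\Lambda$ consists of
finitely many cycles and of pieces of the unstable manifolds of finitely
many saddles. Every typical stable branch of $h_j$ leaves its disk. So it
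can lie in $\Lambda$ only if it shares an arc with one of those unstable
manifolds. This happens for at most countably many branches, which is
negligible for aperiodic measures. For the countably many cycles, we
exclude it by a Kupka--Smale perturbation supported in the wandering set,
which does not change the cycles. Then no typical stable branch lies in
$\Lambda$.

The function $\log|\det Df|$ has negative integral for every invariant
measure, so some iterate $f^m$ contracts the area form $\omega$. Then $f$
contracts $\sum_{j<m}(f^j)^*\omega$. By Moser's theorem, after a smooth
change of coordinates $f$ is dissipative, and hence mildly dissipative.
\end{proof}

\end{document}
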